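\documentclass[onecolumn,amsmath,amssymb,prl]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Slowly moving scatterers in an Anderson insulator: exact order of the diffusion coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an electron on a $d$-dimensional lattice whose random site energies diffuse slowly, with diffusion constant $\gamma$. We prove that, in any energy window where the frozen system is localized, the electron diffusion coefficient lies between two constant multiples of $\gamma\ln^{2d+2}(1/\gamma)$. The self-consistent theory, in which this coefficient is set by the dephasing time, gives $\gamma^{1/2}$ and therefore fails for sufficiently slow motion. For ballistic motion we prove an upper bound that also excludes the dephasing law.
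\end{abstract}
\maketitle

An electron in a frozen random potential does not diffuse at energies below the mobility edge \cite{mott}. Once the scatterers move, the interference that holds it in place is disturbed and the diffusion coefficient $D$ becomes positive. How does $D$ go to zero as the motion is slowed down?

Kogan \cite{kogan} addressed this question by inserting Golubentsev's Cooperon \cite{golubentsev} into the self-consistent theory of localization \cite{vw}. Let $f_t$ be the normalized time correlator of the potential, $\tau$ the elastic time and $l$ the mean free path. For localized states the result is
\begin{equation}\label{old}
D\propto l^2/\tau_\varphi,\qquad \frac1\tau\int_0^{\tau_\varphi}(1-f_t)\,dt\sim1 .
\end{equation}
For diffusive motion $1-f_t\propto\gamma t$, and Eq.~(\ref{old}) gives $D\propto\gamma^{1/2}$. For ballistic motion with speed $u$ it gives $D\propto u^{2/3}$. Thouless's estimate \cite{thouless} and the theory of transient localization \cite{fratini} have the same form, a squared length divided by a relaxation time.

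Other work points to level crossings. Paul and Amir \cite{paul} obtained $D$ from Landau--Zener crossings of neighboring sites, and longer hops were included perturbatively in Ref.~\cite{gik}. Slow local or periodic driving was found to transfer charge over distances logarithmic in the driving time \cite{kns,agb}. Simulations with moving impurities show a plateau $D\sim\hbar/m$, below which $D$ falls at very small speeds \cite{zhang}. On the rigorous side, Kang and Schenker \cite{ks} proved diffusion in Markov potentials. Schenker \cite{schenker} proved that $D$ is quadratic in the amplitude of a weak noise with fixed correlation time, added to a localizing potential. A local adiabatic theorem for localized states was proved in Ref.~\cite{def}. We know of no earlier determination of the order of $D$ in the limit of slow motion.

We determine this order for a lattice model. In the first part of the paper we reduce the dynamics to a static variational problem. In the second part we bound that problem from above by constructing an almost conserved position operator. In the third part we show that no better operator exists. We then treat ballistic motion and discuss the results.

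The Hamiltonian on $\ell^2(\Z^d)$ is
\begin{equation}
H=T+\sum_x v_x|e_x\rangle\langle e_x| ,
\end{equation}
where $e_x$ are the site states, $T$ is nearest-neighbor hopping with unit amplitude, and $\hbar=1$. The energy $v_x$ is the coordinate of a scatterer confined to the cell $x$. The $v_x(t)$ are independent stationary Brownian motions on $[-W/2,W/2]$, reflected at the ends, with generator $\gamma\partial_x^2$, where $\partial_x=\partial/\partial v_x$. At each instant we thus have the Anderson model with uniform disorder and spectrum $\Sigma=[-2d-W/2,2d+W/2]$. We write $\E$ for the average, $H_\Lambda$ for the restriction of $H$ to a set $\Lambda$, and $G_\Lambda(\zeta)=(H_\Lambda-\zeta)^{-1}$.

By localization in a bounded open interval $I$ we mean the fractional moment bound: there are $s\in(0,1)$ and $A_0,\mu>0$ such that
\begin{equation}\label{loc}
\E|G_\Lambda(x,y;\zeta)|^s\le A_0e^{-\mu|x-y|}
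\quad\text{for all }\Lambda\subset\Z^d,\ \re\zeta\in I,\ \im\zeta\ne0 .
\end{equation}
This is known at all energies for $d=1$ and any $W>0$, at all energies for any $d$ and large $W$, and near the band edges for any $d$ and $W$ \cite{am,asfh,aw}.

To resolve the diffusion coefficient in energy, fix a smooth function $0\le\chi\le1$ with compact support in $I$ that does not vanish identically on $\Sigma$. Let $X$ be the operator of the first coordinate $x^1$ and $U_t$ the evolution operator, and put $A_t=U_t^\dagger A(v(t))U_t$ for any observable $A$. The current carried by the window and the mean square of the displacement it produces are
\begin{equation}
J=\chi(H)\,i[H,X]\,\chi(H),\qquad
M(t)=\E\Big\|\int_0^tJ_{t'}\,dt'\;e_0\Big\|^2 .
\end{equation}
If the whole spectrum is localized we may take $\chi=1$ on $\Sigma$. Then $M(t)=\E\|XU_te_0\|^2$ is the ordinary mean square displacement. Nothing is assumed about energies outside $I$. Below, $c$ and $C$ are positive constants that depend only on $d,W,\chi$ and the data in (\ref{loc}).

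\medskip\noindent\textbf{Theorem 1.} \emph{Assume (\ref{loc}). For all small $\gamma$ the limit $D=\lim_{t\to\infty}M(t)/2t$ exists, and}
\begin{equation}\label{main}
c\,\gamma\ln^{2d+2}(1/\gamma)\le D\le C\,\gamma\ln^{2d+2}(1/\gamma).
\end{equation}
\emph{Moreover $|M(t)-2Dt|\le CD/\gamma$ for all $t\ge0$.}\medskip

A qualitative argument, not used in the proof, explains the exponent. Two localized levels a distance $R$ apart are coupled by an amplitude exponentially small in $R$. When they cross, the electron is transferred if $R\lesssim\ln(1/\gamma)$, as in Refs.~\cite{kns,agb}. Within this distance the level spacing is $\delta\sim R^{-d}$. A diffusing level covers this spacing in a time $\delta^2/\gamma$, so $D\sim\gamma R^2/\delta^2=\gamma R^{2d+2}$. The proof has to control the repeated recrossings and the interference that this argument ignores.

\medskip
\emph{First part: reduction to a static problem.} We use the augmented space of Refs.~\cite{pillet,ks}. Its elements are kernels $A(x,y;v)$ that are covariant, that is, unchanged when $x$, $y$ and the potential are translated together. Put
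\begin{equation}
\langle A,B\rangle=\E(Ae_0,Be_0),\qquad \|A\|_*^2=\langle A,A\rangle,\qquad
\|\nabla A\|_*^2=\sum_z\E\|\partial_zA\,e_0\|^2=\E\|\partial_0A\|_{\rm HS}^2 ,
\end{equation}
where HS denotes the Hilbert--Schmidt norm. Transposition preserves these norms. The map $\cA A=i[H,A]$ is bounded and anti-Hermitian. Let $\nabla^2=\sum_z\partial_z^2$ with Neumann conditions, and $\cL=\cA+\gamma\nabla^2$. The Markov property gives Pillet's formula
\[
\E(A_{t'}e_0,B_{t'+t}e_0)=\langle A,e^{t\cL}B\rangle .
\]
The kernel $J$ is imaginary and antisymmetric. Also $\|J\|_*+\|\nabla J\|_*\le C$, since $\|[H,X]\|\le2$ and $\|\partial_0e^{itH}\|_{\rm HS}\le|t|$.

The static problem is
\begin{equation}\label{m}
m(\eps)=\inf_\Phi\Big\{\|\Phi\|_*^2+\|\nabla\Phi\|_*^2+\eps^{-2}\|J+\cA\Phi\|_*^2\Big\}.
\end{equation}
For $\chi=1$ we have $J+\cA\Phi=i[H,X+\Phi]$. So $m$ measures how sensitive to the potential a position operator must be if it is conserved to accuracy $\eps$. Replacing $\Phi$ by its real symmetric part increases none of the three terms, so the infimum may be taken over real symmetric $\Phi$.

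\medskip\noindent\textbf{Lemma 1.} \emph{For $\gamma\le1$, $D$ exists, $|M(t)-2Dt|\le C(1+D/\gamma)$, and}
\begin{equation}\label{sandwich}
c\,m(\sqrt\gamma)-1\le D/\gamma\le C\,[1+m(\gamma)].
\end{equation}

\emph{Proof.} Suppose that $(\eta-\cL)F=J$, with $0\le\eta\le1$ and $\langle1,F\rangle=0$. For $\eta>0$ the last condition is automatic, because $\cL^\dagger1=0$ and $\langle1,J\rangle=0$. Write $F=F_0+F_1$ with $F_0=\E F$. The Poincar\'e inequality gives $\|F_1\|_*\le(W/\pi)\|\nabla F\|_*$.

The kernel $F_0$ commutes with $T$ and has zero diagonal. Hence $\cA F_0(x,y)=i(v_x-v_y)F_0(x,y)$. This kernel has mean zero, and
\[
\|\cA F_0\|_*^2=(W^2/6)\|F_0\|_*^2,\qquad \|\nabla\cA F_0\|_*^2=2\|F_0\|_*^2 .
\]
The inner product of the equation with $\cA F_0$ reads
\[
\|\cA F_0\|_*^2=\langle\cA F_0,\eta F_1-\cA F_1-J\rangle+\gamma\langle\nabla\cA F_0,\nabla F\rangle .
\]
It follows that
\begin{equation}\label{apriori}
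\|F\|_*\le C(1+\|\nabla F\|_*).
\end{equation}
Since also $\gamma\|\nabla F\|_*^2\le\re\langle J,F\rangle$, the solutions are bounded as $\eta\to0$. A weak limit $F$ solves $-\cL F=J$ with $\langle1,F\rangle=0$, and so obeys (\ref{apriori}). Define
\[
D=\re\langle J,F\rangle=\gamma\|\nabla F\|_*^2 .
\]
The complex conjugate kernel solves $\cL^\dagger\bar F=J$. Therefore
\[
M(t)=2\re\int_0^t\langle J,F-e^{t'\cL}F\rangle\,dt'
=2Dt-2\re\langle\bar F,e^{t\cL}F-F\rangle .
\]
The last term is at most $4\|F\|_*^2\le C(1+D/\gamma)$ in modulus.

For the left inequality in (\ref{sandwich}) take $\Phi=F$. From $J+\cA F=-\gamma\nabla^2F$ we get
\[
\|J+\cA F\|_*^2=\gamma\,\re\langle\nabla F,\nabla J+\nabla\cA F\rangle .
\]
Here $\partial_z\cA F=\cA\partial_zF+i[\,|e_z\rangle\langle e_z|,F]$. Summed over $z$, the first term does not contribute to the real part. The squared norms of the second terms add up to at most $2\|F\|_*^2$. By (\ref{apriori}), $\|J+\cA F\|_*^2\le C\gamma(1+D/\gamma)$, so $m(\sqrt\gamma)\le C(1+D/\gamma)$.

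For the right inequality take any real $\Phi$ and put $r=J+\cA\Phi$. Then
\[
\langle J,F\rangle=\langle r,F\rangle+\langle\Phi,\cA F\rangle
=\langle r,F\rangle-\langle\Phi,J\rangle+\gamma\langle\nabla\Phi,\nabla F\rangle ,
\]
and $\langle\Phi,J\rangle$ is imaginary. Using (\ref{apriori}) and optimizing over $\Phi$, we find $\|\nabla F\|_*^2\le C\sqrt{m(\gamma)}\,(1+\|\nabla F\|_*)$. This gives the claim. $\square$\medskip

Theorem 1 now follows from the estimate
\begin{equation}\label{static}
c\ln^{2d+2}(1/\eps)\le m(\eps)\le C\ln^{2d+2}(1/\eps)\qquad\text{for small }\eps ,
\end{equation}
which we prove in the next two parts.

\medskip
\emph{Second part: the upper bound.} We need a weighted form of a lemma of Graf \cite{graf}.

\medskip\noindent\textbf{Lemma 2.} \emph{If $Z\ge0$ does not depend on $v_z$ and $\re\zeta\in I$, then}
\[
\E\,Z|G_\Lambda(x,z;\zeta)|^2\le C(\E Z^2)^{1/2}e^{-\mu|x-z|/2}/|\im\zeta| .
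\]

\emph{Proof.} Write $G_\Lambda e_z=\psi/(v_z-a)$, with $\psi=e_z-G_{\Lambda\setminus z}Te_z$. Neither $\psi$ nor $a$ depends on $v_z$, and $\im a=\|\psi\|^2\,\im\zeta$. The average of $|G_\Lambda(x,z)|^2$ over $v_z$ is therefore at most
\[
\frac{\pi}{W|\im\zeta|}\,\frac{|\psi(x)|^2}{\|\psi\|^2}\le\frac{\pi}{W|\im\zeta|}\,|\psi(x)|^{s/2}.
\]
Now use the Cauchy--Schwarz inequality and (\ref{loc}). $\square$\medskip

The idea is to define, for each energy $E$, a deformed coordinate that is constant wherever a level with energy near $E$ is located. Put $R=\lceil(5/\mu)\ln(1/\eps)\rceil$ and $\delta=c_1R^{-d}$, with a small constant $c_1$. Divide $\Z^d$ into cubic tiles of side $R$. The offset of the tiling is uniformly random and is included in $\E$, so that the construction is covariant. At the end we average $\Phi$ over the offset, which increases none of the norms.

For a tile $Q$ let $Q^+$ be the concentric cube of side $3R$, and let $\rho_Q$ be the distance from $E$ to the spectrum of $H_{Q^+}$. Call $Q$ $\kappa$-resonant if $\rho_Q\le\kappa$. Keep the lattice bonds that have an end in a $\kappa$-resonant tile. Let $n_\kappa(x)$ be the smallest first coordinate in the resulting cluster of $x$, and set
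\begin{equation}
y_E(x)=\frac1\delta\int_\delta^{2\delta}n_\kappa(x)\,d\kappa .
\end{equation}

Let $N_x^z$ be one plus the diameter of the cluster of $x$ when $\kappa=3\delta$ and the $3^d$ tiles with $z\in Q^+$ are declared resonant. This number does not depend on $v_z$. By Wegner's estimate \cite{wegner}, $\Pb(\rho_Q\le3\delta)\le6\delta(3R)^d/W\le Cc_1$. A cluster of diameter $CnR$ requires a self-avoiding chain of $n$ touching resonant tiles that starts next to $x$. There are at most $C^n$ such chains. In each, at least $3^{-d}n-1$ undeclared tiles have disjoint $Q^+$, and these are resonant independently. For small $c_1$ the ratio $N_x^z/R$ thus has an exponential tail, and
\begin{equation}\label{N}
\E(N_x^z)^4\le CR^4 .
\end{equation}
A change of all potentials by at most $h<\delta$ moves each $\rho_Q$ by at most $h$. Since $n_\kappa(x)$ is monotone in $\kappa$, it changes $y_E(x)$ by at most $hN_x^z/\delta$. So for every $z$, almost everywhere,
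\begin{equation}\label{y}
|y_E(x)-x^1|\le N_x^z,\qquad \sum_w|\partial_wy_E(x)|\le N_x^z/\delta .
\end{equation}

Take a smooth real function $\phi$ supported in $(-1,1)$ with $\int\phi^2=1$. Put $g_E(\lambda)=\chi(\lambda)\,\delta^{-1/2}\phi((\lambda-E)/\delta)$, and abbreviate $g_E(H)$ to $g_E$. Only a bounded range of $E$ contributes, and $\int g_E^2\,dE=\chi(H)^2\le1$. Consequently
\begin{equation}\label{cs}
\Big\|\int g_E\,\varphi_E\,dE\Big\|^2\le\int\|\varphi_E\|^2dE
\end{equation}
for vectors $\varphi_E$, and likewise for Hilbert--Schmidt operators. The Helffer--Sj\"ostrand formula \cite{davies} gives a complex measure $\nu_E$, supported in $\re\zeta\in I$, such that
\begin{equation}\label{hs}
g_E(H_\Lambda)=\int G_\Lambda(\zeta)\,d\nu_E(\zeta),\qquad
\int|\im\zeta|^{-k}d|\nu_E|\le C\delta^{1/2-k}\quad(0\le k\le2).
\end{equation}

Our trial kernel is
\begin{equation}\label{trial}
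\Phi=\int g_E\,y_E\,g_E\,dE-\chi(H)X\chi(H),
\end{equation}
where $y_E$ acts by multiplication. It is real and symmetric. It is covariant because a common shift of $y_E$ and $X$ cancels. We claim that
\begin{equation}\label{three}
\|\Phi\|_*\le CR,\qquad\|\nabla\Phi\|_*\le CR/\delta,\qquad\|J+\cA\Phi\|_*\le\eps .
\end{equation}
These bounds give the upper half of (\ref{static}).

Write $G=G_{\Z^d}$. Lemma 2 with $Z=(|x|+N_x^0)^2$, together with (\ref{N}) and (\ref{y}), gives
\begin{equation}\label{yG}
\E\|y_EG(\zeta)e_0\|^2\le CR^2/|\im\zeta| .
\end{equation}
By (\ref{hs}) with $k=1/2$ we get $\E\|y_Eg_Ee_0\|^2\le CR^2$. With (\ref{cs}) this proves the first bound for the integral in (\ref{trial}). Here and in the next step, the term $\chi X\chi$ is estimated in the same way with $R$ and $\delta$ replaced by $1$, and contributes a constant.

The derivative $\partial_0$ of the integrand in (\ref{trial}) consists of $g_Ey_E\partial_0g_E$, its transpose, and $g_E(\partial_0y_E)g_E$. Since $\partial_0G=-G|e_0\rangle\langle e_0|G$, we have $\|y_E\partial_0G\|_{\rm HS}\le\|y_EGe_0\|/|\im\zeta|$. Equations (\ref{yG}) and (\ref{hs}) with $k=3/2$ then give
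\[
\E\|y_E\partial_0g_E\|_{\rm HS}^2\le CR^2/\delta^2 .
\]
For the last term we use translation invariance, then (\ref{y}), and then Lemma 2 with (\ref{hs}):
\[
\E\|(\partial_0y_E)g_E\|_{\rm HS}^2=\E\sum_z|\partial_zy_E(0)|^2\|g_Ee_0\|^2
\le\delta^{-2}\,\E(N_0^0)^2\|g_Ee_0\|^2\le CR^2/\delta^2 .
\]
With (\ref{cs}) this proves the second bound.

Finally, $J+\cA\Phi=i\int g_E[T,y_E]g_E\,dE$. By (\ref{cs}) and transposition,
\[
\|J+\cA\Phi\|_*^2\le\int\|g_E[T,y_E]\|_*^2\,dE
\le2d\int dE\sum_{|x|=1}\E\,|y_E(x)-y_E(0)|^2\|g_Ee_x\|^2 .
\]
The difference $y_E(x)-y_E(0)$ vanishes unless the tile $Q$ containing $x$ has $\rho_Q>\delta$. In that case $g_E(H_{Q^+})=0$, and the resolvent identity gives
\[
g_Ee_x=-\int G(\zeta)\,1_{\Z^d\setminus Q^+}\,T\,G_{Q^+}(\zeta)e_x\;d\nu_E(\zeta).
\]
This involves $G_{Q^+}$ only between $x$ and $O(R^{d-1})$ boundary sites, all at distance at least $R$. Apply Lemma 2 with $z=x$ and $Z=(1+N_0^x+N_x^x)^2$, and (\ref{hs}) with $k=3/2$. We obtain
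\[
\|J+\cA\Phi\|_*^2\le C\delta^{-2}R^{d+1}e^{-\mu R/2}\le\eps^2
\]
for small $\eps$. This completes the proof of (\ref{three}).

\medskip
\emph{Third part: the lower bound.} Let $\Phi$ be any real symmetric kernel. Put $r=J+\cA\Phi$, and let $\Gamma<\infty$ be the expression in braces in (\ref{m}). We shall find two levels with almost equal energies in two distant cells. A small change of two potentials brings them into resonance, where a conserved operator must assign them the same position. This forces $\nabla\Phi$ to be large.

We choose new scales
\[
R=L_0\lfloor c_2\ln(1/\eps)\rfloor,\qquad\delta=R^{-d},\qquad\ell=\lfloor\sqrt R\rfloor ,
\]
where the integer $L_0$ and then the small constant $c_2$ are fixed below. The cells are $\Lambda_0=[0,R)^d$ and its translate $\Lambda_1$ by $2R$ along the first axis.

We now work at real $E\in I$. For finite $\Lambda$, (\ref{loc}) extends to real energies by Fatou's lemma. For infinite $\Lambda$, the resolvent identity and (\ref{loc}) show that the finite-volume Green functions converge almost surely. The limit obeys (\ref{loc}), and we denote it by $G_\Lambda(E)$.

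Let $B_x$ be the cube of radius $\ell$ around $x$, and define
\[
\psi_x=e_x-G_{B_x\setminus x}(E)Te_x,\qquad a_x=E-(Te_x,\psi_x),\qquad\xi_x=v_x-a_x .
\]
Then $\psi_x(x)=1$ and $(H_{B_x}-E)\psi_x=\xi_xe_x$, and neither $\psi_x$ nor $a_x$ depends on $v_x$. For $x\in\Lambda_0$ and $y\in\Lambda_1$ define also $\hat\psi_x=e_x-G_{\Z^d\setminus\{x,y\}}(E)Te_x$, and $\hat\psi_y$ in the same way. These vectors satisfy
\begin{equation}\label{two}
(H-E)\hat\psi_x=(v_x-\hat a_x)e_x+\Delta e_y,\qquad
(H-E)\hat\psi_y=(v_y-\hat a_y)e_y+\Delta e_x .
\end{equation}
The vectors, the numbers $\hat a_x,\hat a_y$ and the tunneling amplitude $\Delta$ do not depend on $v_x$ or $v_y$.

The function $a_x(E)$ has the form $E+\sum_kw_k/(\lambda_k-E)$ with $w_k\ge0$. By Boole's theorem \cite{boole} such a map preserves Lebesgue measure. The same holds for the finite-volume approximations to $\hat a_x$. Using Fatou's lemma for the limit, we get for almost every fixed potential
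\begin{equation}\label{boole}
\big|\{E:|v_x-a_x|\le h\}\big|=2h,\qquad\big|\{E\in I:|v_x-\hat a_x|<h\}\big|\le2h .
\end{equation}

Put $\|\psi\|_x^2=\sum_z(1+|z-x|)^{2d}\psi(z)^2$. Call a site $x$ \emph{good} if $|a_x|\le W/2-\kappa_0$ and $\|\psi_x\|_x\le K$. This event does not depend on $v_x$. We choose $\kappa_0$ and $K$ as follows.

Take an open interval $I_0$ that meets $\Sigma$ and on which $\chi\ge c$. Since $\Sigma$ is the support of the density of states, $\E(e_x,1_{I_0}(H_{B_x})e_x)\ge c$ for large $\ell$. The eigenvalues of $H_{B_x}$ seen at $x$ solve $a_x(E)=v_x$ and have weight $1/a_x'(E)$. Changing variables from $v_x$ to $E$ gives
\[
\int_{I_0}\Pb\big(|a_x|\le\tfrac W2-\kappa_0\big)dE
=W\,\E\big[1(|v_x|\le\tfrac W2-\kappa_0)\,(e_x,1_{I_0}(H_{B_x})e_x)\big]\ge cW-2\kappa_0 .
\]
Also $\Pb(\|\psi_x\|_x>K)\le CK^{-s}$ by (\ref{loc}). So for a small $\kappa_0$ and a large $K\ge1$, both independent of $\eps$, there is a set $\cE\subset I_0$ with $|\cE|\ge c$ such that $\Pb(x\text{ good})\ge c$ for $E\in\cE$.

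Fix $L_0\ge2K$. Then $|\psi_x(x')|\le1/2$ if $x$ is good and $|x'-x|\ge L_0$. Let $h_j$ be the minimum of $|\xi_x|$ over the good sites of $\Lambda_j\cap L_0\Z^d$, with $h_j=\infty$ if there are none.

\medskip\noindent\textbf{Lemma 3.} \emph{For $E\in\cE$ and $\delta\le h\le R^{-d/2}$ we have $\Pb(h_j>h)\le Ce^{-ch/\delta}$.}\medskip

\emph{Proof.} Say that $x\in L_0\Z^d$ is a hit if it is good and $|\xi_x|\le h$. Averaging over $v_x$ shows that this has probability between $ch$ and $Ch$.

For two distinct sites, fix all other potentials and consider the map $(v_x,v_{x'})\mapsto(\xi_x,\xi_{x'})$. Since $\partial_{x'}a_x=-\psi_x(x')^2$, its Jacobian is $1-\psi_x(x')^2\psi_{x'}(x)^2$. This is at least $15/16$ where both sites are good. Each point has at most two such preimages: $a_x$ is fractional-linear in $v_{x'}$ and vice versa, so $v_x$ is a fixed point of a fractional-linear map other than the identity. Hence both sites are hits with probability at most $Ch^2$.

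In a cube of side $Ch^{-1/d}$ the number of hits thus has mean at least $c$ and second moment at most $C$. It is nonzero with probability at least $c$. Because $h^{-1/d}\ge\ell$, the cell contains $\lfloor ch/\delta\rfloor$ such cubes at mutual distances greater than $2\ell$. The hits in different cubes are independent. $\square$\medskip

We also need to know that the tunneling amplitude is rarely much smaller than an exponential of the distance.

\medskip\noindent\textbf{Lemma 4.} \emph{For $x\in\Lambda_0$, $y\in\Lambda_1$ and $E\in I$ we have $\E|\Delta|^{-1/4}\le e^{CR}$.}\medskip

\emph{Proof.} By Fatou's lemma it suffices to work in a large finite cube. For a single uniform variable,
\[
\E|\alpha v+\beta|^{-1/2}\le C\max(|\alpha|,|\beta|)^{-1/2}.
\]
Let $q$ be a polynomial of degree at most one in each of $n$ potentials, and let $q_*$ be the largest modulus of its coefficients. Integrating the variables one at a time gives
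\begin{equation}\label{poly}
\E|q|^{-1/2}\le C^nq_*^{-1/2}.
\end{equation}

Take a shortest lattice path $\pi$ from $x$ to $y$. Let $S_1$ be the set of its outer neighbors, $S=\pi\cup S_1$, and $S_2$ the set of outer neighbors of $S$. All these sets have $O(R)$ sites. Eliminating the complement of $S$ gives the matrix $\mathcal K=H_S-E-TgT$, where $g$ is the restriction of $G_{S^c}(E)$ to $S_2$. The correction $TgT$ acts only within $S_1$.

By (\ref{two}), $\Delta$ is the off-diagonal element of the Schur complement of $\mathcal K$ on $\{x,y\}$. Thus $\Delta=\pm P_1/P_0$. Here $P_0$ is the minor of $\mathcal K$ without the rows and columns $x,y$, and $P_1$ is the minor without row $x$ and column $y$.

Regard $P_1$ as a polynomial in the potentials on $S_1$. The coefficient of their product is, up to sign, the corresponding minor of $H_\pi-E$. A shortest path has no bonds between nonconsecutive sites, so this minor is triangular and equals $\pm1$. By (\ref{poly}), $\E|P_1|^{-1/2}\le e^{CR}$.

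Next, let $\sigma_k$ be the singular values of the real symmetric matrix $g$. Since $H_S-E$ and $T$ are bounded,
\[
|P_0|\le e^{CR}\prod_k(1+\sigma_k)\le e^{CR}\,|\det(1+ig)|
=e^{CR}\,\frac{|\det(g^{-1}+i)|}{|\det g^{-1}|}.
\]
The matrix $g^{-1}$ is the diagonal matrix of the potentials on $S_2$ plus a matrix independent of them. So $q=\det g^{-1}$ is a polynomial of the kind in (\ref{poly}). The numerator is $|q|$ with every variable shifted by $i$, and is at most $e^{CR}q_*$. Hence $\E|P_0|^{1/2}\le e^{CR}$. The Cauchy--Schwarz inequality completes the proof. $\square$\medskip

Call a pair $x\in\Lambda_0$, $y\in\Lambda_1$ \emph{regular} if
\[
|\Delta|\ge\eps^{1/4},\qquad\|\hat\psi_x-\psi_x\|_x\le\delta,\qquad|\hat a_x-a_x|\le\delta/2 ,
\]
and the last two conditions also hold for $y$. This event does not depend on $v_x$ or $v_y$. By Lemma 4, the first condition fails with probability at most $e^{CR}\eps^{1/16}$, which is at most $e^{-R}$ once $c_2$ is small enough. For the others we use
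\[
\hat\psi_x-\psi_x=-G_{\Z^d\setminus\{x,y\}}\,1_{\Z^d\setminus B_x}T\psi_x,\qquad
\hat a_x-a_x=-(Te_x,\hat\psi_x-\psi_x).
\]
Equation (\ref{loc}) and the Cauchy--Schwarz inequality give $\E\|\hat\psi_x-\psi_x\|_x^{s/2}\le C\ell^Ce^{-\mu\ell/2}$. So all pairs are regular except with probability at most $Ce^{-c\sqrt R}$.

Let $x_j$ be the site at which $h_j$ is attained, with ties broken lexicographically. If $h_j=\infty$, take the lowest corner of the cell and replace $\psi_{x_j}$ by $e_{x_j}$. Define the position of the selected level by
\[
\Theta_j=\chi(E)^2x_j^1+(\Phi e_{x_j},\psi_{x_j}).
\]
By covariance, $\Theta_1$ has the same distribution as $\Theta_0+2R\chi(E)^2$. Therefore
\begin{equation}\label{mean}
\int_\cE\E|\Theta_1-\Theta_0|\,dE\ge cR .
\end{equation}
It remains to bound the left side from above in terms of $\Gamma$.

Let $h$ run over the numbers $2^k\delta\le R^{-d/2}$, $k\ge0$. Let $\Omega_h$ be the event that all pairs are regular and $h$ is the least such number with $h\ge\max(h_0,h_1)$. By Lemma 3, $\Pb(\Omega_h)\le Ce^{-ch/\delta}$. The event that no $\Omega_h$ occurs has probability at most $Ce^{-c\sqrt R}$. On that event we bound $\|\Phi e_{x_j}\|^2$ by the sum of $\|\Phi e_x\|^2$ over the cell. By the Cauchy--Schwarz inequality, its contribution to (\ref{mean}) is at most
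\begin{equation}\label{exc}
Ce^{-c\sqrt R}\big(R+R^{d/2}\sqrt\Gamma\big).
\end{equation}

Now suppose that $\Omega_h$ occurs, and write $(x_0,x_1)=(x,y)$. Let $\theta_x(\alpha,\beta)=\chi(E)^2x^1+(\Phi e_x,\hat\psi_x)$, where $\Phi$ is evaluated at $v_x=\alpha$, $v_y=\beta$. Define $\theta_y(\alpha,\beta)$ likewise. We move the two potentials from their actual values to a point of the square
\[
\mathcal S=\{|\alpha-\hat a_x|<\eps,\ |\beta-\hat a_y|<\eps\},
\]
and average over that point. They stay within distance $h$ of $a_x$ and $a_y$, and hence inside $[-W/2,W/2]$. For $\theta_x$ we move $v_x$ first and $v_y$ second. Since $\|\hat\psi_x\|_x\le2K$, the number $\Theta_0$ differs from the average of $\theta_x$ over $\mathcal S$ by at most $b_1+b_2+b_3$, where
\begin{align*}
b_1&=\delta\,\|\Phi e_x\|,\\
b_2&=2K\int_{|\alpha-a_x|\le h}\|\partial_x\Phi\,e_x\|(\alpha,v_y)\,d\alpha,\\
b_3&=\frac K\eps\int_{|\alpha-\hat a_x|<\eps}d\alpha\int_{|\beta-a_y|\le h}\|\partial_y\Phi\,e_x\|(\alpha,\beta)\,d\beta .
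\end{align*}
For $\theta_y$ we move $v_y$ first, and get three terms with $x$ and $y$ exchanged.

On $\mathcal S$ the two levels are in resonance. Put $Y=\chi(E)^2X+\Phi$. Equations (\ref{two}) give the exact identity
\begin{equation}\label{identity}
(\hat\psi_x,[H,Y]\hat\psi_y)=\Delta\,(\theta_y-\theta_x)
+(\alpha-\hat a_x)(\Phi e_x,\hat\psi_y)-(\beta-\hat a_y)(\Phi e_y,\hat\psi_x).
\end{equation}
On the other hand,
\[
[H,Y]=-ir+\chi(E)^2[H,X]-\chi(H)[H,X]\chi(H).
\]
For either of the two vectors, $\|(\chi(H)-\chi(E))\hat\psi\|\le C\|(H-E)\hat\psi\|\le C|\Delta|$, because $\eps\le|\Delta|$. So the last two terms contribute at most $C|\Delta|$ to the left side of (\ref{identity}). The term with $r$ contributes at most $4K^2\Xi$, where
\[
\Xi^2=\sum_z(1+|z-y|)^{-2d}\|re_z\|^2,\qquad\E\,\Xi^2\le C\eps^2\Gamma .
\]
Dividing (\ref{identity}) by $|\Delta|\ge\eps^{1/4}$, we see that the average of $|\theta_y-\theta_x|$ over $\mathcal S$ is at most $C+b_4$, with
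\[
b_4=C\eps^{-1/4}\,\frac1{4\eps^2}\iint_{\mathcal S}\big(\eps\|\Phi e_x\|+\eps\|\Phi e_y\|+\Xi\big)\,d\alpha\,d\beta .
\]

We claim that each of these error terms obeys
\begin{equation}\label{b}
\int_\cE\E\,1_{\Omega_h}b_k^2\,dE\le Ch^3\delta^{-1}\Gamma .
\end{equation}
In each case we sum over the possible selected sites and do the energy integral at fixed potential, using (\ref{boole}).

The term $b_1$ involves only the label $x$, which satisfies $|\xi_x|\le h$. The left side of (\ref{b}) is at most $\delta^2\cdot2h\,R^d\|\Phi\|_*^2\le2\delta h\Gamma$.

The term $b_2$ also involves only the label $x$, and it does not depend on $v_x$. Given the other potentials, $|\xi_x|\le h$ has probability at most $2h/W$. After the Cauchy--Schwarz inequality in $\alpha$, the left side of (\ref{b}) is at most
\[
Ch^2\sum_{x\in\Lambda_0}\int dE\;\E\,1(|\xi_x|\le h)\|\partial_x\Phi\,e_x\|^2\le Ch^3R^d\Gamma .
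\]

The term $b_3$ does not depend on $v_x$ or $v_y$. Given the other potentials, $|\xi_x|,|\xi_y|\le h$ has probability at most $(2h/W)^2$. The Cauchy--Schwarz inequality in $\alpha$ and $\beta$ gives a factor $h/\eps$, and we get
\[
\frac{Ch^3}\eps\sum_{x\in\Lambda_0}\sum_{y\in\Lambda_1}\int_I dE\;\E\,1(|v_x-\hat a_x|<\eps)\|\partial_y\Phi\,e_x\|^2
\le Ch^3\sum_{x,y}\E\|\partial_y\Phi\,e_x\|^2\le Ch^3R^d\Gamma .
\]
The sum over $y$ costs nothing here, since it is already part of $\|\nabla\Phi\|_*^2$.

For $b_4$, the Cauchy--Schwarz inequality and (\ref{boole}) bound the contribution of one pair by $C\eps^{-1/2}\cdot\eps^{-2}\cdot\eps\cdot\eps^2\Gamma=C\eps^{1/2}\Gamma$. There are $R^{2d}$ pairs, and $R^{2d}\eps^{1/2}\le\delta^2$ for small $\eps$. Since $R^d=1/\delta$ and $h\ge\delta$, this proves (\ref{b}).

We now combine (\ref{mean}), (\ref{exc}) and (\ref{b}), applying the Cauchy--Schwarz inequality on each $\Omega_h$:
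\[
cR\le C+C\delta\sqrt\Gamma\sum_h(h/\delta)^{3/2}e^{-ch/\delta}
+Ce^{-c\sqrt R}\big(R+R^{d/2}\sqrt\Gamma\big).
\]
The sum over $h$ is bounded. For large $R$ it follows that $\Gamma\ge cR^2/\delta^2=cR^{2d+2}$. This proves (\ref{static}), and with it Theorem 1.

\medskip
The trial kernel (\ref{trial}) does not refer to the dynamics, so it also applies to scatterers with inertia. Let $\dot v_x=p_x$, with elastic reflection at $\pm W/2$. At independent Poisson times of rate $1/\tau_{imp}$, let $p_x$ be redrawn from a symmetric distribution with variance $u^2$. We take the stationary process. The motion is ballistic for $t\ll\tau_{imp}$ and diffusive, with $\gamma=u^2\tau_{imp}$, for $t\gg\tau_{imp}$.

\medskip\noindent\textbf{Theorem 2.} \emph{Assume (\ref{loc}). For this motion and all $u,\tau_{imp},t>0$,}
\begin{equation}\label{ball}
M(t)\le C\ln^2(2+t)+Cu^2t\min(t,\tau_{imp})\ln^{2d+2}(2+t).
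\end{equation}

\emph{Proof.} Take $\Phi$ from (\ref{three}) with $\eps=\min(\eps_0,1/t)$, where $\eps_0$ is a small constant. Put $r=J+\cA\Phi$ and $w=\sum_zp_z\partial_z\Phi$, so that $\|w\|_*=u\|\nabla\Phi\|_*$. By the chain rule,
\[
\int_0^tJ_{t'}dt'=\Phi_0-\Phi_t+\int_0^tr_{t'}dt'+\int_0^tw_{t'}dt' .
\]
By stationarity, the first three terms have total norm at most $2\|\Phi\|_*+t\|r\|_*\le C\ln(2+t)$.

For the last term we use a standard resolvent bound \cite{klo}. Let $\cL'$ be the generator for the present dynamics, and $\varrho$ the spectral measure of the stationary process $w_t$. Then
\[
\E\Big\|\int_0^tw_{t'}dt'\,e_0\Big\|^2\le C\int\frac{d\varrho(\omega)}{\omega^2+t^{-2}}
=Ct\,\re\langle w,(t^{-1}-\cL')^{-1}w\rangle .
\]
The right side does not decrease when $\cL'$ is replaced by its Hermitian part, which is the generator of the redrawing. The kernel $w$ is an eigenvector of that generator with eigenvalue $-1/\tau_{imp}$. So the right side is at most $Ct\min(t,\tau_{imp})\|w\|_*^2$, and (\ref{three}) gives (\ref{ball}). $\square$\medskip

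We can now compare with Eq.~(\ref{old}). For diffusive motion, Theorem 1 shows that $D\tau_\varphi/l^2$ does not tend to a positive constant. It vanishes as $\gamma^{1/2}\ln^{2d+2}(1/\gamma)$. For ballistic motion take $\tau_{imp}\ge1/u$ and $t=1/u$, which is much longer than $\tau_\varphi\propto u^{-2/3}$. Equation (\ref{old}) predicts $M\propto u^{-1/3}$, whereas Theorem 2 gives $M\le C\ln^{2d+2}(1/u)$.

The power of the logarithm in (\ref{main}) is $4$, $6$ and $8$ in one, two and three dimensions. In one dimension the theorems hold for any disorder and all energies. In higher dimensions they hold at all energies for strong disorder, and near the band edges for any disorder. Extended states elsewhere in the spectrum do not affect them. For weak disorder in the interior of the two-dimensional band, the theorems are conditional on (\ref{loc}), which is expected to hold there.

\section{Conclusions}

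We have found the exact order of the diffusion coefficient of localized electrons in a slowly diffusing random potential: $D$ is of order $\gamma\ln^{2d+2}(1/\gamma)$. The qualitative conclusion of Ref.~\cite{kogan}, that localization is replaced by slow diffusion, is confirmed. The rate, however, is not the dephasing rate. In terms of the dephasing time, $D$ is of order $\tau_\varphi^{-2}\ln^{2d+2}\tau_\varphi$ rather than $\tau_\varphi^{-1}$. The lower bound shows that $D/\gamma$ diverges, and its proof traces this to resonances at distances of order $\ln(1/\gamma)$.

The results have definite limits. They concern a lattice on which each scatterer stays in its own cell, whereas Ref.~\cite{kogan} treats freely moving scatterers in the continuum. They are asymptotic at fixed disorder and fixed energy window. They do not exclude Eq.~(\ref{old}), or the plateau of Ref.~\cite{zhang}, at intermediate speeds, and they do not describe the crossover at the mobility edge. We have not determined the prefactor in (\ref{main}). For ballistic motion we have only an upper bound. The qualitative argument suggests $D\sim u\ln^{d+2}(1/u)$ in that case, but we have not proved this.

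The same equation describes light in an array of coupled waveguides, with the propagation distance in the role of time. The results therefore apply to such arrays when the random propagation constants drift slowly along the guides in the manner considered here.

\end{document}
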